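\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\AAA}{\mathfrak{a}}
\newcommand{\BBB}{\mathfrak{b}}
\newcommand{\CCC}{\mathfrak{c}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\ccc}{\mathcal{C}}
\newcommand{\ttt}{\mathcal{T}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\free}{\mathsf{free}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\embr}{\mathrm{embr}}
\newcommand{\lra}{\longrightarrow}

\title{On the removal of curvature from deformations of triangulated models}
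\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the curvature compensating deformations of De Deken and Lowen to a complete noetherian local base ring $R$, and we determine when they recover the original category up to Morita equivalence. This happens for all curved deformations of cohomologically bounded above $A_{\infty}$-categories if and only if $R$ is regular or has positive residue characteristic. Over every other $R$, we construct a deformation of a finite dimensional algebra for which all finite uncurved twisted objects are contractible. In positive characteristic, we also show that the compactly generated deformations of the derived category of a bounded above dg algebra form a formal moduli problem on simplicial commutative artinian algebras.
\end{abstract}

\section{Introduction}

In non-commutative algebraic geometry, spaces are represented by dg or $A_{\infty}$ models of triangulated categories, and one expects Hochschild cohomology to govern their deformations. What the Hochschild complex actually governs are \emph{curved} deformations, which have no derived category in the classical sense. The curvature does depend on the chosen generators, however. One may thus hope to remove it by passing to a Morita equivalent model. The question whether this can be done is known as the curvature problem.

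For a Hochschild $2$-cocycle, De Deken and Lowen \cite{DL} collect the relevant objects in a \emph{curvature compensating deformation}. They show that it only depends on the cohomology class, and that it consists of uncurved twisted objects over the curved deformation \cite[Propositions 4.5, 4.7]{DL}. It can be too small, and even zero. Deciding when it is a true deformation of the given category, and treating bases other than $k[\epsilon]$, are left open in \cite[Remarks 4.4, 4.10]{DL}.

Some hypothesis is needed, as Keller and Lowen showed by means of the graded field \cite{KL}. The natural one is that the cohomology be bounded above, which holds for proper categories and for perfect complexes on quasi-compact quasi-separated schemes. Under this hypothesis, the following is known. Lurie removes the curvature over artinian bases if there are generators without self-extensions in degrees $\geq 2$ \cite[\S 5.3]{DAGX}. Lowen and Van den Bergh, working in characteristic zero, remove it over $k[[t]]$, where nilpotence of the curvature suffices. They also remove it over $k[t]/t^{n+1}$ for those deformations which extend to $k[t]/t^{n+2}$ \cite{LV15}. Blanc, Katzarkov and Pandit treat $k[[t]]$ over any field, on the level of deformation spaces, and note that their argument does not carry over to $k[\epsilon]$ \cite{BKP}. For schemes there are results of a geometric nature \cite{LV13, Kurama}. In a different direction, Lehmann and Lowen keep the curvature and modify the notion of derived category \cite{Lehmann, LL}. To our knowledge, the general bounded above case was undecided already over $k[\epsilon]$.

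In this paper we decide it over every complete noetherian local ring, including those of mixed characteristic. For a curved deformation $\AAA$ of an $A_{\infty}$-category $\AAA_0$, let $\AAA^{cc}$ be the category of finite uncurved twisted objects over $\AAA$. We call the curvature \emph{removable} if the reductions of these objects generate the perfect derived category of $\AAA_0$. Equivalently, $\AAA$ is Morita equivalent to an uncurved deformation (Proposition \ref{propmorita}).

\begin{theorem}\label{thmmain}
For a complete noetherian local ring $R$ with residue field $k$, the following are equivalent:
\begin{enumerate}
\item $R$ is regular or $k$ has positive characteristic.
\item Every $R$-deformation of a cohomologically bounded above $A_{\infty}$-category has removable curvature.
\item For every $R$-deformation $\AAA$ of a non-zero finite dimensional graded commutative algebra, we have $H^0(\AAA^{cc}) \neq 0$.
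\end{enumerate}
\end{theorem}

Thus, in characteristic $p$, the extension hypothesis of \cite{LV15} is superfluous, and every second Hochschild class of a bounded above dg algebra comes from a Morita deformation. In characteristic zero, the hypothesis cannot be dropped for any $n \geq 1$, not even for the three dimensional algebra $H^{\ast}(S^2 \vee S^3; k)$. We also obtain the best possible conditions in the two remaining directions:
\begin{enumerate}
\item[(a)] Over any $R$, vanishing of the cohomology in degrees $\geq 3$ suffices (Theorem \ref{thmkoszul}). For singular $R$ of residue characteristic zero, the bound $3$ is optimal (Proposition \ref{propweyl}).
\item[(b)] Over a regular $R$, the curvature is removable if and only if it is nilpotent (Theorem \ref{thmkoszul}). Over a singular $R$, nilpotence is not sufficient, whatever the characteristic (Proposition \ref{propnilp}).
\end{enumerate}

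Our method is to tensor an object with a \emph{finite} free dg $R$-algebra which approximates $k$. For $R = k[[t]]$ and the Koszul complex, this gives the two-sided cone of \cite{LV15}. Over a singular ring, Tate's process of killing cycles \cite{Tate} introduces polynomial variables and destroys finiteness. In residue characteristic $p$, we can truncate each variable at its $p$-th power, and so we find finite approximations of every order (\S \ref{parmodels}). In characteristic zero, the first polynomial variable and an Eisenbud operator \cite{Eisenbud} generate a Weyl algebra, and a trace argument excludes finite objects (\S \ref{parweyl}).

In the Appendix \S \ref{parappendix}, we apply the same approximations to derived base rings. We show that in characteristic $p$, compactly generated deformations form a formal moduli problem on simplicial commutative artinian algebras. Over a field of positive characteristic, this answers a question raised by Kurama for derived categories of varieties \cite[Remark 11.3]{Kurama}.

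Two questions are not settled here. Our counterexamples are proper but not smooth, and we do not know whether curvature is always removable for smooth and proper categories in characteristic zero. Further, the Appendix does not cover all of the $E_2$-algebras that are allowed as bases in \cite{DAGX}.

\section{Twisted objects over a local ring}\label{partwisted}

Throughout, $R$ is a commutative complete noetherian local ring with maximal ideal $\mm$ and residue field $k$, and $t_1, \dots, t_e$ is a minimal set of generators of $\mm$. Unadorned tensor products are over $R$, and gradings are cohomological. In this section we introduce curvature compensating deformations over $R$, and we relate them to Morita equivalence.

\subsection{Deformations}

We use the language of curved $A_{\infty}$-categories ($cA_{\infty}$-categories) from \cite[\S 2]{DL}. All of them are small and strictly unital. The operations $\mu_n$ are viewed as maps of degree one between the shifted modules, and signs follow the Koszul rule. We write $c_A$ for the curvature $(\mu_0)_A$. For a morphism $f: A \lra B$, the first two $cA_{\infty}$-identities read
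\begin{equation}\label{eqbianchi}
\mu_1(c_A) = 0, \qquad \mu_1(\mu_1(f)) + \mu_2(c_B, f) \pm \mu_2(f, c_A) = 0.
\end{equation}

\begin{definition}
An \emph{$R$-deformation} is an $R$-linear $cA_{\infty}$-category $\AAA$ for which all modules $\AAA(A,B)^i$ are flat and $\mm$-adically complete, and all curvatures lie in $\mm\AAA$. Its \emph{reduction} is the $A_{\infty}$-category $\AAA_0 = k \otimes \AAA$. We call $\AAA_0$ \emph{cohomologically bounded above} if for every object $A$ we have $H^i\AAA_0(A,A) = 0$ for $i \gg 0$.
\end{definition}

The bound is allowed to depend on $A$. By flatness, $\mm^n\AAA/\mm^{n+1}\AAA = \mm^n/\mm^{n+1} \otimes_k \AAA_0$.

\subsection{Curvature compensating deformations}\label{parcc}

Let $\free(\AAA)$ be the category of finite sums of shifts of objects of $\AAA$, with matrices as morphisms. A \emph{connection} on $M \in \free(\AAA)$ is an endomorphism $\delta$ of degree one. Twisting by connections replaces $\mu$ by $\embr_{\delta}(\mu) = \sum_n \mu\{\delta^{\otimes n}\}$, in which the connections are inserted in all possible ways \cite[\S 2.4]{DL}. In particular, $(M, \delta)$ has curvature $\sum_{n \geq 0} \mu_n(\delta^{\otimes n})$. Twisting by $\delta$ and then by $\psi$ amounts to twisting by $\delta + \psi$.

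Let $\tw(\AAA_0)$ be the $A_{\infty}$-category of twisted complexes over $\AAA_0$. Its objects are the uncurved couples $(M, \delta)$ for which $\delta$ is strictly triangular for some ordering of the summands. The category $H^0\tw(\AAA_0)$ is triangulated, and its idempotent completion is the perfect derived category. A collection of objects \emph{generates} if no proper thick subcategory contains it.

The \emph{total deformation} $\AAA^{tot}$ consists of the couples $(M, \delta)$ over $\AAA$ whose reduction is in $\tw(\AAA_0)$. If $M$ has $r$ summands, then any $r$ consecutive copies of $\delta$ contribute a factor in $\mm$. Hence $\embr_{\delta}(\mu)$ converges, and $\AAA^{tot}$ is again an $R$-deformation.

\begin{definition}
The \emph{curvature compensating deformation} $\AAA^{cc} \subseteq \AAA^{tot}$ is the full subcategory of uncurved objects. An object of $\tw(\AAA_0)$ is \emph{liftable} if it is the reduction of an object of $\AAA^{cc}$. The curvature of $\AAA$ is \emph{removable} if the liftable objects generate $H^0\tw(\AAA_0)$.
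\end{definition}

For $R = k[\epsilon]$, the category $\AAA^{cc}$ is the curvature compensating deformation of $\tw(\AAA_0)$ in the sense of \cite{DL}, by \cite[Proposition 4.7]{DL}.

We need a basis free notation. Take $A \in \AAA$ and put $\aaa = \AAA(A,A)$. A graded free $R$-module $K$ of finite rank gives an object $K \otimes A \in \free(\AAA)$ with endomorphisms $\End_R(K) \otimes \aaa$. A differential $D$ on $K$ gives a connection $D \otimes 1_A$. By strict unitality, and with the appropriate sign convention for $D \otimes 1_A$, the only effect of twisting by it is to add $[D, -] \otimes 1$ to $\mu_1$.

For any dg $R$-algebra $(Q, d)$, we endow $Q \otimes \aaa$ with the $cA_{\infty}$-structure obtained by extending the $\mu_n$ by means of the product of $Q$, and adding $d$ to $\mu_1$. For $\psi \in (Q \otimes \aaa)^1$ we put
\begin{equation}\label{eqcurv}
c(\psi) = \mu_0 + d\psi + \sum_{n \geq 1} \mu_n(\psi^{\otimes n});
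\end{equation}
this sum will always be finite for us. If $(K,D)$ is a dg $Q$-module, then $Q \lra \End_R(K)$ is a morphism of dg algebras. Denoting the image of $\psi$ by $\psi_K$, we conclude:
\begin{equation}\label{eqflat}
\text{if } c(\psi) = 0, \text{ then } (K \otimes A, \, D \otimes 1_A + \psi_K) \text{ is uncurved.}
\end{equation}

\subsection{Morita equivalence}

A full subcategory $\BBB \subseteq \CCC$ of an $R$-deformation is a \emph{Morita embedding} if the objects of $\BBB_0$ generate $H^0\tw(\CCC_0)$. \emph{Morita equivalence} of $R$-deformations is the equivalence relation generated by Morita embeddings and by strictly unital $cA_{\infty}$-isomorphisms $F$ whose component $F_0$ vanishes modulo $\mm$.

\begin{proposition}\label{propmorita}
The curvature of $\AAA$ is removable if and only if $\AAA$ is Morita equivalent to an uncurved $R$-deformation. In this case, $\AAA \subseteq \AAA^{tot} \supseteq \AAA^{cc}$ are Morita embeddings.
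\end{proposition}

\begin{proof}
The last claim, and with it the ``only if'' part, holds by definition. Since an uncurved deformation has removable curvature, it remains to show that removability is Morita invariant. An isomorphism $F$ acts on connections by $\delta \mapsto \sum_n F_n(\delta^{\otimes n})$. This preserves uncurved objects and is compatible with reduction, so it preserves removability.

Let $\BBB \subseteq \CCC$ be a Morita embedding, and put $\ttt = H^0\tw(\BBB_0) \subseteq \ttt' = H^0\tw(\CCC_0)$. A collection of objects of $\ttt$ generates $\ttt$ if and only if it generates $\ttt'$. Thus removability for $\BBB$ implies removability for $\CCC$. Conversely, let $X \in \ttt'$ be liftable. It is a summand of an object of $\ttt$, and the cone of the complementary idempotent is an object $Y \in \ttt$ isomorphic to $X \oplus \Sigma X$. By Lemma \ref{lemlift}, $Y$ is liftable over $\CCC$, and any lift of $Y$ is a twisted object over $\BBB$. If the objects $X$ generate, then so do the objects $Y$.
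\end{proof}

The following lemma is of a familiar type, compare \cite{Lowen05, Kreeke}.

\begin{lemma}\label{lemlift}
If $X \cong Y$ in $H^0\tw(\CCC_0)$ and $X$ is liftable, then $Y$ is liftable.
\end{lemma}

\begin{proof}
We work in $\CCC^{tot}$. Let $M$ be an uncurved lift of $X$, let $N$ be any lift of $Y$, and let $f: M \lra N$ lift a cocycle $\bar{f}$ representing the isomorphism. Suppose $c_N$ and $\mu_1(f)$ vanish modulo $\mm^n$, as they do for $n = 1$. By \eqref{eqbianchi}, the couple $(c_N, \mu_1(f))$ defines a cocycle in $\mm^n/\mm^{n+1} \otimes_k C$, where
$$C = \End(Y) \oplus \Hom(X,Y), \qquad \partial(\alpha, \beta) = (\mu_1(\alpha), \, \mu_1(\beta) + \mu_2(\alpha, \bar{f})).$$
Up to shift, $C$ is the cone of the quasi-isomorphism $\mu_2(-, \bar{f})$, so it is acyclic. Adding $\alpha$ to the connection of $N$ and $\beta$ to $f$, with $\alpha$ and $\beta$ zero modulo $\mm^n$, changes the cocycle by $\partial(\alpha, \beta)$. We can therefore make $c_N$ and $\mu_1(f)$ vanish modulo $\mm^{n+1}$. The process converges by completeness.
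\end{proof}

\begin{remark}
Restriction along a Morita embedding is a quasi-isomorphism of Hochschild complexes which respects the $B_{\infty}$-structure \cite{Keller}. Hence, in the settings of \cite{KL, LV15}, a class coming from a Morita deformation has removable curvature. Conversely, these papers use the derived reduction $k \otimes^L -$. On $\AAA^{cc}$ it agrees with $k \otimes -$ if $R$ is regular, and also if all complexes $\AAA_0(A,B)$ have bounded above cohomology. Indeed, in the latter case each complex $\AAA^{cc}(M,N)$ is the sum of a contractible complex and a bounded above complex of flat modules, as one sees by lifting a splitting of its reduction.
\end{remark}

\subsection{Curvature classes}

Let $M \in \AAA^{tot}$ lift $X \in \tw(\AAA_0)$. Modulo $\mm^2$, we can write $c_M = \sum_j t_j \otimes \gamma_j$ for cocycles $\gamma_j \in \End(X)^2$. We call the classes $\kappa^j_X = [\gamma_j]$ the \emph{curvature classes} of $X$. If $f$ lifts a cocycle $\bar{f}: X \lra Y$ of any degree, then $\mu_1(f)$ vanishes modulo $\mm$. Reducing \eqref{eqbianchi} modulo $\mm^2$, we find $\kappa^j_Y [\bar{f}] = [\bar{f}] \kappa^j_X$. In particular, $\kappa^j_X$ does not depend on $M$. We say that $\AAA$ has \emph{nilpotent curvature} if all the classes $\kappa^j_A \in H^{\ast}\AAA_0(A,A)$, for $A \in \AAA$, are nilpotent.

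\begin{proposition}\label{propnecessary}
Removable curvature is nilpotent.
\end{proposition}

\begin{proof}
By naturality, if $(\kappa^j)^n$ vanishes on two terms of a triangle, then $(\kappa^j)^{2n}$ vanishes on the third. Hence the objects on which $\kappa^j$ is nilpotent form a thick subcategory. It contains all liftable objects.
\end{proof}

\section{Finite models of the residue field}\label{parparmodels}

In this section we construct objects of $\AAA^{cc}$ of the form $Q \otimes A$, for a finite dg algebra $Q$ which only depends on $R$ and on a bound for the cohomology of $\AAA_0(A,A)$. We find $Q$ in \S \ref{parmodels} and the connection in \S \ref{parconn}, and in \S \ref{pargen} we show that the reduction of $Q \otimes A$ generates $A$.

\subsection{Finite models}\label{parmodels}

We call a dg algebra \emph{commutative} if it is graded commutative and its odd elements have square zero.

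\begin{definition}
A \emph{finite model} is a commutative dg $R$-algebra $Q$ in degrees $\leq 0$, which is free of finite total rank over $R$, with $Q^0 = R$ and $d(Q^{-1}) = \mm$.
\end{definition}

Since $H^0Q = k$, each $H^{-i}Q$ is a finite dimensional $k$-vector space.

\begin{example}\label{exkoszul}
The Koszul complex $R\langle x_1, \dots, x_e \rangle$ with $dx_j = t_j$ is a finite model. Its cohomology $H^{-i}$ vanishes for $i > \mathrm{codepth}\, R = e - \mathrm{depth}\, R$ \cite[\S 1.6]{BH}. The codepth is zero if and only if $R$ is regular.
\end{example}

\begin{proposition}\label{propmodel}
Suppose $k$ has characteristic $p > 0$. For every $N$, there is a finite model $Q$ with $H^{-i}Q = 0$ for $1 \leq i \leq N$.
\end{proposition}

\begin{proof}
Let $Q$ be a finite model and let $z \in Q^{-n}$ be a cycle, with $n \geq 1$. We construct a finite model $Q' \supseteq Q$ which agrees with $Q$ in degrees $\geq -n$, and which has $Q'^{-n-1} = Q^{-n-1} \oplus Ry$ with $dy = z$. Then $H^{-i}Q' = H^{-i}Q$ for $i < n$ and $H^{-n}Q' = H^{-n}Q/k[z]$, where $k[z]$ is the span of the class of $z$. Starting from the Koszul complex, finitely many such steps prove the proposition.

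If $n$ is even, let $Q' = Q \oplus Qy$ be obtained by adjoining an exterior variable $y$.

If $n$ is odd, first adjoin a polynomial variable $y$ with $dy = z$. Since $p \in \mm$, there is an $x \in Q^{-1}$ with $dx = p$. The element
$$w = y^p - xzy^{p-1} \in Q[y]$$
is homogeneous of even degree $-p(n+1)$. As $z^2 = 0$, the element $zy^{p-1}$ is a cycle, whence
$$dw = pzy^{p-1} - pzy^{p-1} = 0.$$
Thus $Q' = Q[y]/(w)$ is a commutative dg algebra. Since $w$ is central and monic in $y$, the algebra $Q'$ is free over $Q$ on $1, y, \dots, y^{p-1}$. It has the required form because $p \geq 2$.
\end{proof}

Apart from the truncation by $w$, this is Tate's construction \cite{Tate}. The special behaviour of $p$-th powers of polynomial variables is well known in the study of dg algebra resolutions, see for instance \cite{DP}.

\subsection{Connections}\label{parconn}

Fix an $R$-deformation $\AAA$, an object $A$ and a finite model $Q$. Put $\aaa = \AAA(A,A)$ and $\aaa_0 = k \otimes \aaa$. Elements of $Q^{-i} \otimes \aaa$ are said to have \emph{weight} $i$. The differential $d$ of $Q$ lowers the weight by one, whereas the operations $\mu_n$ add up the weights of their arguments.

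\begin{proposition}\label{propconn}
Suppose that
\begin{equation}\label{eqobs}
H^{-i}Q \otimes_k H^{i+2}\aaa_0 = 0 \qquad \text{for all } i \geq 1.
\end{equation}
Then there is an element $\psi \in \bigoplus_{i \geq 1} Q^{-i} \otimes \aaa^{i+1}$ with $c(\psi) = 0$.
\end{proposition}

\begin{proof}
For $\psi$ of this form, the sum \eqref{eqcurv} is finite because $Q$ is bounded. Let $c_i \in Q^{-i} \otimes \aaa^{i+2}$ be the component of weight $i$ of $c = c(\psi)$. Since $\mu_0 \in \mm\aaa$, there is a $\psi$ of weight one with $d\psi = -\mu_0$, and then $c_0 = 0$.

Suppose that $i \geq 1$ and that $c_j = 0$ for $j < i$. The first identity in \eqref{eqbianchi}, for the structure twisted by $\psi$, is
$$dc + \mu_1(c) + \sum_{n \geq 2} \sum_{a + b = n-1} \mu_n(\psi^{\otimes a}, c, \psi^{\otimes b}) = 0.$$
The double sum only has components of weight $> i$. In weights $i-1$ and $i$ we thus find
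$$dc_i = 0, \qquad \mu_1(c_i) + dc_{i+1} = 0.$$
By flatness, the cohomology of $(Q \otimes \aaa, d)$ in weight $i$ is $H^{-i}Q \otimes \aaa = H^{-i}Q \otimes_k \aaa_0$, and $\mu_1$ induces the differential of $\aaa_0$ on it. The two equations say that $c_i$ defines a cocycle in $H^{-i}Q \otimes_k \aaa_0^{i+2}$. By \eqref{eqobs}, it is a coboundary. This means that there are $\eta \in Q^{-i} \otimes \aaa^{i+1}$ and $\zeta \in Q^{-i-1} \otimes \aaa^{i+2}$ with
$$d\eta = 0, \qquad c_i + \mu_1(\eta) + d\zeta = 0.$$
Replacing $\psi$ by $\psi + \eta + \zeta$ changes $c$ by $\mu_1(\eta) + d\zeta$ and by terms of weight $> i$. After this replacement, $c_j = 0$ for $j \leq i$. As $Q$ is bounded, we reach $c = 0$ in finitely many steps.
\end{proof}

\subsection{Generators}\label{pargen}

Let $\psi$ be an element of positive weight with $c(\psi) = 0$, as in Proposition \ref{propconn}. Put $\bar{Q} = k \otimes Q$. Then $\bar{Q}^{<0}$ is a nilpotent dg ideal with quotient $k$. Every finite dimensional dg $\bar{Q}$-module $V$ therefore has a full flag of dg submodules, and in an adapted basis both $d_V$ and $\bar{Q}^{<0}$ act by strictly triangular matrices. By \eqref{eqflat}, applied over $k$, we obtain a twisted complex
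$$T(V) = (V \otimes_k A, \, d_V \otimes 1_A + \psi_V) \in \tw(\AAA_0).$$
We have $T(k) = A$ and $T(\Sigma V) \cong \Sigma T(V)$. A short exact sequence of dg modules yields a block triangular connection, and hence a triangle in $H^0\tw(\AAA_0)$. Again by \eqref{eqflat}, the object $T(\bar{Q})$ is liftable, with lift
$$(Q \otimes A, \, d \otimes 1_A + \psi_Q) \in \AAA^{cc}.$$

\begin{proposition}\label{propgen}
The object $A$ lies in the thick subcategory generated by $T(\bar{Q})$ in each of the following cases:
\begin{enumerate}
\item $H^i\aaa_0 = 0$ for $i \gg 0$.
\item $Q$ is the Koszul complex and the classes $\kappa^j_A$ are nilpotent.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose $n$ with $H^i\aaa_0 = 0$ for $i > n$. Starting from $\bar{Q} \lra k$, we successively adjoin finitely many free generators in order to kill the cohomology of the kernel in degrees $-1, \dots, -n+1$. This gives an exact sequence
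$$0 \lra C \lra F \lra k \lra 0$$
of finite dimensional dg modules, in which $F$ is an iterated extension of shifts of $\bar{Q}$, and $H^{-i}C = 0$ for $i < n$. Consider the triangle
$$T(C) \lra T(F) \lra A \lra \Sigma T(C).$$
Its last arrow is an element of $H^1$ of the complex $\Hom(A, T(C)) = C \otimes_k \aaa_0$. The differential of this complex is the sum of $d_C \otimes 1$, of $1 \otimes \mu_1$, and of terms involving $\psi$. These preserve the degree in $\aaa_0$, raise it by one, and raise it by at least two, respectively. Since $C$ is bounded, filtering by this degree gives a convergent spectral sequence with $E_2 = H^{\ast}C \otimes_k H^{\ast}\aaa_0$. In total degree one, we have $\bigoplus_i H^{-i}C \otimes_k H^{i+1}\aaa_0 = 0$. So the last arrow vanishes and $A$ is a summand of $T(F)$, which is an iterated extension of shifts of $T(\bar{Q})$.

(2) Now $\bar{Q}$ is the exterior algebra on $x_1, \dots, x_e$, with zero differential. Write $\sum_j x_j \otimes \gamma_j$ for the component of weight one of $\psi$. The equation $c_0 = 0$ reads $c_A = -\sum_j t_j\gamma_j$, so the reduction $\bar{\gamma}_j$ represents $-\kappa^j_A$. Put $V_j = \bar{Q}/(x_{j+1}, \dots, x_e)$, so that $V_0 = k$ and $V_e = \bar{Q}$. The exact sequence $0 \lra x_jV_j \lra V_j \lra V_{j-1} \lra 0$, in which $x_jV_j \cong \Sigma V_{j-1}$, shows that $T(V_j)$ is a shifted cone of a morphism
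$$g: T(V_{j-1}) \lra \Sigma^2 T(V_{j-1}).$$
Up to signs, $g$ is multiplication by the coefficient of $x_j$ in the image of $\psi$ in $V_j \otimes_k \aaa_0$. In the basis of monomials ordered by degree, $g$ is thus triangular with diagonal entries $\pm\bar{\gamma}_j$.

The triangular matrices form an $A_{\infty}$-subalgebra of $\End(T(V_{j-1}))$. Taking the diagonal is a strict surjective morphism onto a product of copies of $\aaa_0$. Hence some power of $[g]$ is represented by a strictly triangular cocycle, and a further power $[g]^m$ is zero. The cone of $[g]^m$ has a shift of $T(V_{j-1})$ as a summand. By the octahedral axiom, it is an iterated extension of shifts of $T(V_j)$. So $T(V_{j-1})$ lies in the thick subcategory generated by $T(V_j)$, and we conclude by descending induction on $j$.
\end{proof}

\section{Deformations}\label{pardef}

In this section we prove Theorem \ref{thmmain}. The positive results in \S \ref{parremovable} follow from \S \ref{parparmodels}. The counterexamples in \S \ref{parweyl} and \S \ref{parnilp} both belong to the family of square zero algebras described in \S \ref{parsquare}.

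\subsection{Removable curvature}\label{parremovable}

\begin{theorem}\label{thmp}
Suppose $k$ has positive characteristic. Every $R$-deformation $\AAA$ of a cohomologically bounded above $A_{\infty}$-category has removable curvature.
\end{theorem}

\begin{proof}
For $A \in \AAA$, choose $N$ with $H^i\AAA_0(A,A) = 0$ for $i > N + 2$, and take $Q$ as in Proposition \ref{propmodel}. Then \eqref{eqobs} holds. By Propositions \ref{propconn} and \ref{propgen} (1), $A$ lies in the thick subcategory generated by a liftable object.
\end{proof}

\begin{theorem}\label{thmkoszul}
Let $R$ be arbitrary, and let $\AAA$ be an $R$-deformation with
$$H^i\AAA_0(A,A) = 0 \qquad \text{for } A \in \AAA \text{ and } 3 \leq i \leq \mathrm{codepth}\, R + 2.$$
Then the curvature of $\AAA$ is removable if and only if it is nilpotent. In particular:
\begin{enumerate}
\item if $R$ is regular, this equivalence holds for all $R$-deformations;
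\item if $H^i\AAA_0(A,A) = 0$ for all $A$ and all $i \geq 3$, the curvature is removable.
\end{enumerate}
\end{theorem}

\begin{proof}
By Example \ref{exkoszul}, the Koszul complex satisfies \eqref{eqobs}. Now apply Propositions \ref{propconn} and \ref{propgen} (2) for one implication, and Proposition \ref{propnecessary} for the other. In case (2), the curvature classes have square zero for degree reasons.
\end{proof}

\subsection{Square zero algebras}\label{parsquare}

Let $N$ be a complex of finitely generated free $R$-modules in degrees $\geq 2$ with $dN \subseteq \mm N$, and let $c \in \mm N$ be a cocycle of degree $2$. We make
$$\AAA(N,c) = R \oplus N$$
into a curved dg algebra with $N \cdot N = 0$, differential $d$ and curvature $c$. The axioms hold because $d^2 = 0$, $dc = 0$ and $c$ is central. It is an $R$-deformation of the graded commutative algebra $k \oplus (k \otimes N)$ with zero differential.

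Write $A$ for the unique object. Every object of $\free(\AAA(N,c))$ is of the form $K \otimes A$, and a connection on it is a sum $\delta = D \otimes 1 + \theta$ with $D \in \End_R(K)^1$ and $\theta \in (\End_R(K) \otimes N)^1$. Its curvature $1 \otimes c + d\delta + \delta^2$ vanishes if and only if
\begin{equation}\label{eqsquare}
D^2 = 0, \qquad 1 \otimes c + \partial\theta = 0,
\end{equation}
where $\partial = [D,-] \otimes 1 + 1 \otimes d$ is the differential of $\End_R(K) \otimes N$.

\begin{lemma}\label{lemzero}
Suppose \eqref{eqsquare} holds and $(k \otimes K, D)$ is acyclic. Then $(K \otimes A, \delta)$ and its reduction are zero in the respective homotopy categories.
\end{lemma}

\begin{proof}
By Nakayama's Lemma, $K$ is contractible. The endomorphism complex of $(K \otimes A, \delta)$ is an extension of the contractible complexes $\End_R(K)$ and $\End_R(K) \otimes N$. So it is acyclic, and the same argument applies after reduction.
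\end{proof}

\subsection{Deformations in characteristic zero}\label{parweyl}

Suppose $R$ is singular. By Cohen's structure theorem, $R = P/I$ for a regular local ring $(P, \nn)$ and an ideal $0 \neq I \subseteq \nn^2$. We lift the $t_j$ to generators of $\nn$. Choose an ideal $I'$ with $\nn I \subseteq I' \subseteq I$ and $I/I' \cong k$, choose $f \in I \setminus I'$, and write
$$f = \sum_j a_jt_j, \qquad a_j \in \nn.$$
We define $\AAA_R = \AAA(N,c)$ by
$$N = Ru_1 \oplus \dots \oplus Ru_e \oplus Rv, \quad |u_j| = 2, \quad |v| = 3, \quad du_j = a_jv, \quad c = -\sum_j t_ju_j.$$
Note that $dc = -fv = 0$. The reduction of $\AAA_R$ has dimension $e + 2$, and it vanishes in degrees $> 3$.

\begin{proposition}\label{propweyl}
Let $(K \otimes A, D \otimes 1 + \theta)$ be an uncurved twisted object over $\AAA_R$, and put $H = H^{\ast}(k \otimes K, D)$. Then $\dim_k H^{\mathrm{even}}$ and $\dim_k H^{\mathrm{odd}}$ are zero in $k$. In particular, if $k$ has characteristic zero, then $H^0(\AAA_R^{cc}) = 0$ and all liftable objects are contractible.
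\end{proposition}

\begin{proof}
Write $\theta = \sum_j X_j \otimes u_j + Y \otimes v$, with $X_j$ of degree $-1$ and $Y$ of degree $-2$. In terms of graded commutators, \eqref{eqsquare} becomes
$$D^2 = 0, \qquad [D, X_j] = t_j, \qquad [D, Y] = \sum_j a_jX_j.$$
Put $S = P/I'$. The kernel of $S \lra R$ is $fS \cong k$. Lift $K$ to a graded free $S$-module $\tilde{K}$, and lift the operators to $\tilde{D}$, $\tilde{X}_j$, $\tilde{Y}$. Multiplication by $f$ identifies $\End_k(k \otimes K)$ with the kernel of $\End_S(\tilde{K}) \lra \End_R(K)$. So there are $\chi, \xi_j, W \in \End_k(k \otimes K)$, with $\chi$ of degree $2$, such that
$$\tilde{D}^2 = f\chi, \qquad [\tilde{D}, \tilde{X}_j] = t_j + f\xi_j, \qquad [\tilde{D}, \tilde{Y}] = \sum_j a_j\tilde{X}_j + fW.$$
Let bars denote reduction to $k$. From $[\tilde{D}, \tilde{D}^2] = 0$ we get $[\bar{D}, \chi] = 0$, and from $a_j \in \nn$ we get $[\bar{D}, \bar{Y}] = 0$. Thus $\chi$ and $\bar{Y}$ act on $H$. Using $a_jf = 0$ in $S$, we compute
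$$f[\chi, \bar{Y}] = [\tilde{D}^2, \tilde{Y}] = [\tilde{D}, [\tilde{D}, \tilde{Y}]] = \sum_j a_jt_j + f[\bar{D}, W] = f(1 + [\bar{D}, W]).$$
Consequently,
$$\chi\bar{Y} - \bar{Y}\chi = 1 \qquad \text{on } H.$$
Both operators are even, so they preserve the finite dimensional spaces $H^{\mathrm{even}}$ and $H^{\mathrm{odd}}$. Taking the trace on each of these proves the first claim. In characteristic zero it follows that $H = 0$, and Lemma \ref{lemzero} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
In the bounded above case, the curvature is nilpotent. So (1) implies (2) by Theorems \ref{thmp} and \ref{thmkoszul} (1). Clearly (2) implies (3). If (1) fails, then $\AAA_R$ violates (3) by Proposition \ref{propweyl}.
\end{proof}

\begin{example}\label{exsphere}
Take $R = k[t]/t^{n+1}$ with $n \geq 1$. Then $\AAA_R = R \oplus Ru \oplus Rv$, with $du = t^nv$ and $c = -tu$, is a deformation of $H^{\ast}(S^2 \vee S^3; k)$. In characteristic zero, it is not Morita equivalent to an uncurved deformation.

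In characteristic $p$, the least rank of $K$ for a non-contractible object of $\AAA_R^{cc}$ is exactly $2p$. Indeed, for such an object $H \neq 0$. If $H$ were concentrated in one parity, $K$ would be homotopy equivalent to a non-zero free complex with zero differential, contradicting $[D, X_1] = t$. So both dimensions in Proposition \ref{propweyl} are at least $p$. On the other hand, consider the finite model
$$Q = R\langle x \rangle[y]/(y^p), \qquad dx = t, \quad dy = t^nx,$$
of rank $2p$. Its cohomology lies in degrees $0$ and $1 - 2p$. It satisfies \eqref{eqobs} because $2p + 1 > 3$, and by Proposition \ref{propgen} the reduction of $Q \otimes A$ is a generator.
\end{example}

\subsection{Deformations with nilpotent curvature}\label{parnilp}

Finally, we show that boundedness cannot be weakened to nilpotence in Theorem \ref{thmp}. That the nilpotence criterion can fail for infinitesimal deformations is pointed out in the introduction of \cite{LV15}, with a reference to \cite{KL}. In fact it fails over every singular base.

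\begin{proposition}\label{propnilp}
Let $R$ be singular, of any characteristic. There is an $R$-deformation $\AAA$ of a non-zero graded commutative algebra whose curvature classes have square zero, and for which all liftable objects are contractible.
\end{proposition}

\begin{proof}
Let $F$ be the minimal free resolution of $k$, and put $F^{\vee} = \Hom_R(F,R)$. Take $\AAA = \AAA(N,c)$, where $N = \Sigma^{-1}(F^{\vee})^{\geq 1}$ and $c$ is the differential of $1 \in (F^{\vee})^0 = R$. The second equation in \eqref{eqsquare} says that $1_K \otimes 1$ extends to a cocycle of degree zero in
$$\End_R(K) \otimes F^{\vee} \cong \Hom_R(K \otimes F, K).$$
So $K \lra K \otimes F$ has a retraction, and $H^{\ast}K$ embeds in $H^{\ast}(K \otimes k)$. As $K \otimes k$ is a complex of vector spaces, we can compose $K \lra K \otimes k$ with a projection onto $H^{\ast}K$ and obtain a quasi-isomorphism. Thus the perfect complex $K$ is quasi-isomorphic to a sum of shifts of $k$. Since $R$ is singular, $k$ has infinite projective dimension, so $K$ is acyclic. We conclude by Lemma \ref{lemzero}.
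\end{proof}

\section{Appendix: derived base rings}\label{parappendix}

In this appendix we prove a version of Theorem \ref{thmp} for deformation spaces. Let $k$ be a field of characteristic $p > 0$, let $E$ be a dg $k$-algebra with $H^iE = 0$ for $i \gg 0$, and let $\ccc$ be its derived $\infty$-category. For instance, $\ccc$ can be the quasi-coherent derived category of a quasi-compact quasi-separated $k$-scheme \cite{BV}. All tensor products are now derived.

\subsection{Formal moduli problems}

An $E_{\infty}$-algebra $B$ over $k$ is \emph{artinian} if $H^{\ast}B$ is finite dimensional and lies in degrees $\leq 0$, and $H^0B$ is local with residue field $k$. A \emph{formal moduli problem} is a functor from artinian algebras to spaces which is contractible on $k$ and preserves the pullbacks
\begin{equation}\label{eqpull}
B = B_1 \times_{B_{12}} B_2, \qquad H^0B_i \lra H^0B_{12} \text{ surjective for } i = 1, 2.
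\end{equation}
Let $\Def(B)$ be the space of compactly generated $B$-linear categories $\ccc_B$ together with an equivalence $k \otimes_B \ccc_B \simeq \ccc$. We use the following results of Lurie.
\begin{enumerate}
\item[(L1)] There is a formal moduli problem $\Def^{\wedge}$ with $\pi_0\Def^{\wedge}(k \oplus k[n]) = HH^{n+2}(E)$ for $n \geq 0$, and a natural map $\Def(B) \lra \Def^{\wedge}(B)$ which is an inclusion of connected components (\cite[\S 5.3]{DAGX}, see also \cite[\S 1]{BKP}).
\item[(L2)] For a pullback \eqref{eqpull}, base change identifies $B$-modules with bounded above cohomology with compatible triples of such modules over $B_1$, $B_2$ and $B_{12}$ \cite[Theorem 16.2.0.2]{SAG}.
\end{enumerate}

\subsection{Deformations over simplicial commutative algebras}

\begin{theorem}\label{thmfmp}
The restriction of $\Def$ to simplicial commutative artinian $k$-algebras is a formal moduli problem, and on these algebras $\Def \lra \Def^{\wedge}$ is an equivalence. In particular, $\pi_0\Def(k \oplus k[n]) = HH^{n+2}(E)$ for all $n \geq 0$.
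\end{theorem}

\begin{proof}
Every such algebra is obtained from $k$ by finitely many pullbacks along maps $k \lra k \oplus k[n]$ with $n \geq 1$. By (L1) and induction, it suffices to show that for a pullback \eqref{eqpull} of simplicial commutative algebras, every compatible triple $(\ccc_1, \ccc_2, \ccc_{12})$ of deformations comes from $\Def(B)$. Let $\xi \in \Def^{\wedge}(B)$ be the point defined by the triple.

For a compact generator $G$ of $\ccc$ and an artinian algebra $B'$, let $\Def_G(B')$ be the space of deformations $\ccc_{B'}$ together with a compact lift $G'$ of $G$. The module $B'$ is a finite extension of shifts of $k$. So $k \otimes_{B'} -$ detects zero objects, $G'$ is a generator, and $\End(G')$ has bounded above cohomology. By Morita theory, $\Def_G$ classifies deformations of the algebra $\End(G)$. By (L2), it is a formal moduli problem.

The fibre $Z$ of $\Def_E \lra \Def^{\wedge}$ is then a formal moduli problem as well. By (L1), it classifies compact lifts of $E$ to the trivial deformation. For a finite dimensional vector space $V$, the space $Z(k \oplus V[n]) \simeq \Omega Z(k \oplus V[n+1])$ consists of the automorphisms of the trivial lift over $k \oplus V[n+1]$ which reduce to the identity. Hence
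\begin{equation}\label{eqfibre}
\pi_0Z(k \oplus V[n]) = V \otimes_k H^{n+1}E.
\end{equation}

The normalized chain complex of $B$ is a commutative dg algebra in the sense of \S \ref{parmodels}. We adjoin exterior variables to it which kill the maximal ideal of $H^0B$, and then we proceed as in Proposition \ref{propmodel}, with $w = y^p$. Each step produces a finite extension of shifts of the previous algebra. We obtain an artinian $B$-algebra $Q$ which is perfect as a $B$-module, with $H^0Q = k$ and $H^{-j}Q \otimes_k H^{j+2}E = 0$ for all $j \geq 1$. The $j$-th stage of the finite Postnikov tower of $Q$ is a pullback of $k \lra k \oplus V[j+1]$, with $V = H^{-j}Q$ \cite[\S 7.4.1]{HA}. By \eqref{eqfibre}, the space $Z(k \oplus V[j+1])$ is connected. Going up the tower, we can therefore lift the image of $\xi$ in $\Def^{\wedge}(Q)$ to $\Def_E(Q)$.

Now change base to $Q \otimes_B B_i$ for $i \in \{1, 2, 12\}$. By (L1), we obtain compatible compact lifts of $E$ to the categories $Q \otimes_B \ccc_i$. Their underlying objects $G_i \in \ccc_i$ are again compatible, and they are compact because $Q$ is perfect over $B$. Their common reduction $G \in \ccc$ is a module over $\bar{Q} = k \otimes_B Q$ with $k \otimes_{\bar{Q}} G \simeq E$. By the bar resolution, $E$ lies in the localizing subcategory generated by $G$, so $G$ is a compact generator. Thus the couples $(\ccc_i, G_i)$ define a point of
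$$\Def_G(B_1) \times_{\Def_G(B_{12})} \Def_G(B_2) \simeq \Def_G(B).$$
Its image in $\Def(B)$ induces the given triple.
\end{proof}

\begin{remark}
Theorem \ref{thmfmp} is false in characteristic zero. The obstruction against lifting a perfect module along a first order deformation is the action of the Hochschild class on it, which is its curvature class \cite{Lowen08}. By Proposition \ref{propweyl}, the class of Example \ref{exsphere} for $n = 1$ acts non-trivially on every non-zero perfect module over $H^{\ast}(S^2 \vee S^3; k)$. It does not come from a compactly generated deformation.
\end{remark}

\end{document}
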